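\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Acr}{A_{\mathrm{cris}}}
\newcommand{\Bcr}{B_{\mathrm{cris}}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Dcr}{D_{\mathrm{cris}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\newcommand{\B}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\lm}{\preccurlyeq}
\newcommand{\gm}{\succcurlyeq}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
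\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Non-vanishing of odd symmetric power $L$-functions]{A positive proportion of non-vanishing\\ for odd symmetric power $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd $r\ge3$, we prove that there is a level at which a positive proportion of the holomorphic newforms $f$, ordered by weight, satisfy $L(1/2,\sym^rf)\ne0$. Such forms exist in every sufficiently large even weight.

The proof uses no moments. We show that the Bloch--Kato Selmer group of $\sym^rf$ is non-zero in only $O(h)$ weights along suitable $p$-adic families of slope $h$. The linear dependence on $h$ comes from effective estimates for $p$-adic periods and from an Atkin--Lehner symmetry linking each family to an ordinary one. A theta lift and a congruence argument then show that a central zero would make the Selmer group non-zero.
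\end{abstract}
\maketitle

\section{Introduction}

The usual way to show that a positive proportion of the $L$-functions in a family are non-zero at the central point is to compare mollified first and second moments. For modular $L$-functions this was done by Iwaniec--Sarnak \cite{IS}, and for a single large weight see Balkanova--Frolenkov \cite{BF21}. For the symmetric square it was done by Khan \cite{Khan}; see also \cite{BF26}. For standard $L$-functions of level one, Jin \cite{Jin} and Xue \cite{Xue} have recently gone further by $2$-adic methods.

For higher symmetric powers, no second moment of the required strength is available. Hoffstein--Jung--Lee \cite{HJL} and Cai--Fan--She \cite{CFS} used cubic theta functions to find non-zero symmetric cube central values. Huang--S\"odergren \cite{HS} evaluated the first moment of $L(1/2,\sym^3\phi)$ over Maass forms. They deduced that $\gg T^{10/9-\epsilon}$ of the $\asymp T^2$ values with $t_\phi\le T$ are non-zero. There are also $p$-adic results, on twists of a fixed form \cite{DJR} and on forms in a Hida family \cite{PS}. However, at a fixed level a Hida family contains only $O(K)$ of the $\asymp K^2$ newforms of weight at most $K$.

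In this paper, we obtain a positive proportion for every odd symmetric power, for holomorphic forms in the weight aspect.

\subsection{Main result}

Let $H_k(q)$ be the set of newforms of weight $k$ for $\Gamma_0(q)$. Our levels have a prime factor dividing them exactly once, so no $f\in H_k(q)$ has complex multiplication. By Newton--Thorne \cite{NT}, $L(s,\sym^rf)$ is then the $L$-function of a cusp form on $\GL(r+1)$. We normalize it to have center $1/2$. Given an imaginary quadratic field $E$ with character $\chi_E$, put
\[
 \mathcal N(k)=\#\{f\in H_k(q):\ L(\tfrac12,\sym^rf)\,L(\tfrac12,\sym^rf\otimes\chi_E)\ne0\}.
\]

\begin{theorem}\label{thm:main}
Let $r\ge3$ be odd and let $E$ be an imaginary quadratic field. There is a level $q$ such that, for all $X\ge1$,
\begin{equation}\label{eq:main}
 \#\{k\ge2\text{ even}:\ \mathcal N(k)\le X\}\ll_{r,E,q}X .
\end{equation}
\end{theorem}

Since $\#H_k(q)\asymp_qk$, the order of magnitude in \eqref{eq:main} is best possible.

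\begin{remark}
The level has the form $q=Np^4$, with $N$ squarefree and $p$ a prime which may be taken arbitrarily large. Some restriction is necessary, since for example every symmetric cube of level one has root number $-1$. We do not make $N$ or the implied constant explicit, and the method does not apply to Maass forms.
\end{remark}

\begin{remark}
No hypothesis on the zeros or the size of $L$-functions is made. Section~\ref{sec:proof} uses the endoscopic classification for unitary groups \cite{Mok,KMSW,CZ}. As with other applications of that theory, we inherit its reliance on the twisted weighted fundamental lemma; see \cite{AGIKMS}.
\end{remark}

\subsection{Applications}

Let $r$ and $q$ be as in Theorem~\ref{thm:main}.

\begin{corollary}[Positive proportion]\label{cor:prop}
We have
\[
 \liminf_{K\to\infty}\
 \frac{\sum_{k\le K}\#\{f\in H_k(q):L(\tfrac12,\sym^rf)\ne0\}}{\sum_{k\le K}\#H_k(q)}>0 .
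\]
\end{corollary}

\begin{corollary}[Individual weights]\label{cor:weights}
For every sufficiently large even $k$ there is $f\in H_k(q)$ with $L(1/2,\sym^rf)\ne0$. For each $\delta>0$ there is $c>0$ such that, for large $K$, at least $ck$ such forms exist for all but $\delta K$ of the even $k\le K$.
\end{corollary}

\begin{corollary}[Linear periods]\label{cor:periods}
Write $r=2a-1$. For a positive proportion of the newforms $f$ of level $q$, the lift $\sym^rf$ to $\GL(2a)$ has a non-zero period over $\GL(a)\times\GL(a)$.
\end{corollary}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}

Write $k=2m+2$, and let $W_f$ be the self-dual twist of the $p$-adic Galois representation of $\sym^rf$. We first show that $H^1_f(E,W_f)=0$ for many $f$.

We consider forms with a twist of level $Np^2$ whose $U_p$-eigenvalue has integral valuation $h$. By Liu--Wan--Xiao \cite{LWX}, these lie in a family $Y_h$ of bounded degree over a disc containing \emph{all} integers $m$. On $Y_h$ we construct an analytic function $F_h$, which vanishes at the classical points of large weight with non-zero Selmer group, such that
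\[
 \sup_{Y_h}|F_h|\le p^{Ch},\qquad |F_h(y_1)|\ge p^{-Ch}\quad\text{at one interior point }y_1 .
\]
Jensen's formula leaves $O(h)$ exceptional weights. Thus each $h\le cK$ supplies $\gg K$ good forms of weight at most $K$, for a total of $\gg K^2$. A bound $O(h^2)$ would give only $K^{3/2}$.

For the upper bound, the local condition at $p$ is described by a crystalline period with a pole of order $h$. As in Kisin \cite{Kisin}, we construct the period one polar term at a time, and we check that each term costs only a constant factor.

For the lower bound, note that in weight $k=h+1$ the Atkin--Lehner involution exchanges slope $h$ with slope $0$. Hence $Y_h$ contains a \emph{twin} of an ordinary form, with the same Selmer group. The ordinary forms lie in one fixed Hida family, so a single form with trivial Selmer group serves for a whole arithmetic progression of slopes. Passing between twins is the idea behind the ping-pong argument of Newton--Thorne \cite{NT}; Proposition~\ref{prop:twin} makes it quantitative. The initial form is obtained by level raising, following Bertolini--Darmon \cite{BD} and Zhang \cite{Zhang}.

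Finally, we show that a central zero forces $H^1_f(E,W_f)\ne0$. This principle is due to Skinner--Urban \cite{SU} and, for root number $-1$, to Bella\"iche--Chenevier \cite{BC04,BC09}. Our forms are ramified at $p$, so we include a proof. It follows their lattice argument, starting from a cuspidal theta lift.

\subsection*{Organization and notation}

Section~\ref{sec:prelim} constructs the ordinary form and proves the estimates for period rings. Section~\ref{sec:selmer} treats the Selmer groups. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} proves the corollaries.

Throughout, $r=2a-1$ and $n=2a$. We write $G=\operatorname{Gal}(\overline\Q_p/\Q_p)$, and $\eps$ is the cyclotomic character, of Hodge--Tate weight $1$. We identify $\overline\Q_p$ with $\mathbb C$. Cochains are continuous and carry the supremum norm, as do reduced affinoid algebras, and $\partial$ is the coboundary. The notation
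\[
 X\lm Y\qquad\text{means}\qquad X\le p^{O(h)}Y .
\]
Implied constants may depend on $r$, $E$ and the data fixed in Lemma~\ref{lem:seed} and Section~\ref{subsec:halo}, but never on $h$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Galois representations}

For a two-dimensional representation $\rho$ of determinant $\eps$, put
\[
 W=\sym^r\rho\otimes\eps^{1-a},\qquad\text{so that}\qquad W\simeq W^\vee(1).
\]
For $f\in H_{2m+2}(q)$, let $\rho_f$ be the associated representation, twisted to have weights $m+1$ and $-m$. The corresponding $W_f$ is pure of weight $-1$, so $H^1(E_v,W_f)=0$ for $v\nmid p$. Suppose that $f$ is principal series at $p$, and put $B_e=\Bcr^{\varphi=1}$. Then by \cite{BK},
\begin{equation}\label{eq:Hf}
 H^1_f(G,W_f)=\ker\bigl(H^1(G,W_f)\to H^1(G,W_f\otimes B_e)\bigr)
\end{equation}
has dimension $a$, while $H^1(G,W_f)$ has dimension $n$.

If $\rho|_G$ has a given subcharacter $\psi_1$ with quotient $\psi_2$, we write $W^-$ for the quotient of $W|_G$ with graded pieces $\psi_1^i\psi_2^{r-i}\eps^{1-a}$, $0\le i<a$. The image in $H^1(G,W^-)$ of a class $c$ is denoted by $c^-$.

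\subsection{An ordinary form with trivial Selmer group}

\begin{lemma}\label{lem:seed}
There are an arbitrarily large prime $p$ split in $E$, a squarefree integer $N$ prime to $p$ with a prime factor inert in $E$, and a $p$-ordinary $g\in H_2(N)$, with the following properties.
\begin{enumerate}
\item The residual representation $\bar\rho$ of $g$ has image $\GL_2(\F_p)$.
\item $\bar\rho|_G$ is a non-split extension of an unramified character $\bar u$ by $\eps\bar u^{-1}$, and $\bar u^2\ne1$.
\item The map $H^1(G_{E,Np},W_g)\to\bigoplus_{v\mid p}H^1(E_v,W_g^-)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $A_b:y^2+xy=x^3+b$ is semistable, with discriminant $\Delta=-b(1+432b)$ and $j$-invariant $1/\Delta$. By Serre's density theorem, there are arbitrarily large split primes $p$ with $a_p(A_1)\ne0,\pm1$. By Serre--Tate theory, $A_b[p]|_G$ splits for only one of the classes $b\bmod p^2$ with $b\equiv1\pmod p$. Choose $b$ in another such class, divisible by an inert prime, and with $\Delta$ squarefree. Then $\bar\rho=A_b[p]$ satisfies (2). It satisfies (1) by Mazur's theorem, and it is ramified at every prime dividing $\Delta$.

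Call a prime $\ell\nmid p\Delta$ \emph{admissible} if it is inert in $E$, is a primitive root modulo $p$, and $\bar\rho(\mathrm{Frob}_\ell)$ has eigenvalues $\pm(\ell,1)$. For such $\ell$,
\[
 H^1(E_\ell,\overline W)=H^1(E_\ell,\F_p)\oplus H^1(E_\ell,\F_p(1)).
\]
These two lines are isotropic and pair non-trivially. The first is the unramified line, and we call the second the ordinary line. For a finite set $\Sigma$ of admissible primes, let $\mathrm{Sel}_\Sigma\subset H^1(E,\overline W)$ consist of the classes that have $c^-=0$ above $p$, are ordinary at $\Sigma$, and are unramified elsewhere. All these conditions are isotropic.

Suppose that $\mathrm{Sel}_\Sigma\ne0$. It contains a non-zero class $c$ coming from $H^1(\Q,\overline W\otimes\chi_E^s)$, with $s=0$ or $1$. Since $-1\in\GL_2(\F_p)$ acts by $-1$ on the irreducible module $\overline W$, the restriction of $c$ to $\ker\bar\rho\cap G_E$ is a surjection onto $\overline W$. Choose $\sigma\notin G_E$ with $\bar\rho(\sigma)=\pm\mathrm{diag}(\lambda,1)$, where $\lambda$ is a primitive root and the sign is such that $\sigma$ has the eigenvalue $1$ on $\overline W\otimes\chi_E^s$. After multiplying $\sigma$ by an element of $\ker\bar\rho\cap G_E$, we have $c(\sigma)\notin\operatorname{im}(\sigma-1)$. Chebotarev's theorem now gives an admissible $\ell\notin\Sigma$ with $c_\ell\ne0$.

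By global reciprocity, every $c'\in\mathrm{Sel}_{\Sigma\cup\{\ell\}}$ has $\langle c_\ell,c'_\ell\rangle=0$, and hence $c'_\ell=0$. Thus $\mathrm{Sel}_{\Sigma\cup\{\ell\}}\subsetneq\mathrm{Sel}_\Sigma$, and after finitely many steps $\mathrm{Sel}_\Sigma=0$. By Diamond--Taylor \cite{DT}, $\bar\rho$ arises from a weight two newform $g$ of level $N=|\Delta|\prod_{\ell\in\Sigma}\ell$, which is necessarily ordinary.

A non-zero class in the kernel in (3) can be scaled to a class with values in a lattice $W^\circ$ and with non-zero reduction. We check that the reduction satisfies the conditions defining $\mathrm{Sel}_\Sigma$, which is a contradiction. Above $p$ this holds because $H^1(G,W^{\circ,-})$ is torsion-free. At $v\mid N$, the local class is torsion. If $v\mid\Delta$, it is unramified, since monodromy has rank $n-1$ modulo $p$ and so $H^1(I_v,W^\circ)$ is torsion-free. If $v\in\Sigma$, the quotient of $W^\circ$ with graded pieces $\eps^i$, $1-a\le i\le0$, has torsion-free $H^1$. The class dies in this quotient, so its reduction is ordinary.
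\end{proof}

We fix these data, with $p>2n+10$. By (2), every graded piece of $\overline W|_G$ is different from $1$ and $\eps$, and so is $\eps\bar u^{-2}$.

\subsection{Estimates in period rings}\label{subsec:rings}

In this subsection all indices $i,j$ are $O(h)$, and $L$ is a fixed finite extension of $\Q_p$. Let $\theta:\BdR^+\to\Cp$ be the usual map and put $\xi=[p^\flat]-p$. Define
\[
 B_{[i,j)}=t^i\BdR^+/t^j\BdR^+,\qquad
 \B_j=B_e\cap t^{-j}\BdR^+=t^{-j}(\Bcr^+)^{\varphi=p^j}.
\]
We norm these spaces by the lattices coming from $t^i\Ainf$ and $t^{-j}\Acr$, respectively. The fundamental exact sequence is
\[
 0\to\Q_p\to\B_j\to B_{[-j,0)}\to0 .
\]
Let $\breve K$ be the completion of the maximal unramified extension of $\Q_p(\mu_{p^2})$.

\begin{lemma}\label{lem:rings}
\begin{enumerate}
\item The products, inclusions and projections among the spaces $B_{[i,j)}$ have norm $\lm1$, as do the maps $\B_j\to B_{[-j,i)}$ and $\breve K\to B_{[0,j)}$. The inclusions are bounded below by $p^{-O(h)}$.
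\item The map $\B_j\to B_{[-j,0)}$ has a linear section of norm $\lm1$. For $b\in\B_j$ we have $\|b\|\lm\|b\bmod t\BdR^+\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\ge1$ put $X=\xi/p^c$, and let $\OO\subset\BdR^+$ be the ring of series $\sum a_lX^l$ with $a_l\in\Ainf$. It is $G$-stable and contains $\Acr$. We have $\OO\cap t\BdR^+=X\OO$ and $\OO/X\OO=\OO_{\Cp}$. Modulo $t^j$, the ring $\OO$ lies between $\Ainf$ and $p^{-cj}\Ainf$.

If $v\in\OO[1/p]$ for one value of $c$ and $\theta(v)\ne0$, then for all large $c$ the element $v$ is a Teichm\"uller element times a unit of $\OO$. Fix $u\in(\Bcr^+)^{\varphi=p}$ with $\theta(u)=1$. Fix $c$ so large that the preceding statement holds for $t/\xi$, that $u\in\OO^\times$, and that $\exp(t/p^2)\in\OO^\times$. The last condition gives $\mu_{p^2}\subset\OO$. Since $[p^\flat]\in p\OO^\times$, the lattices $t^i\OO$ and $X^i\OO$ agree up to $p^{O(|i|)}$. This proves (1).

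The map $\theta:(\Bcr^+)^{\varphi=p}\to\Cp$ is surjective, hence open. Therefore, for $0\le l<j$, the leading term of an element of $X^l\OO$ can be removed by subtracting an element
\[
 t^lu^{j-l-1}u_l\in p^{-O(1)}\OO,\qquad u_l\in(\Bcr^+)^{\varphi=p},\quad\|u_l\|\le p^{O(l+1)} .
\]
Each step thus costs a constant in the norm defined by $\OO$. After $j$ steps we obtain lifts of norm $\lm1$, and lifting an orthonormal basis gives the section. Finally, $b$ differs from the lift of its polar part by an element of $\Q_p$, which can be read off modulo $t\BdR^+$.
\end{proof}

Fix a finite extension $K/\Q_p$ and $\delta>0$. Let $S$ be a reduced affinoid algebra. A representation $V=S^d$ of $G$, of bounded rank, is called \emph{small} if $G$ acts through $\GL_d(S^\circ)$ and $\|g-1\|\le p^{-\delta}$ for $g\in G_K$. Let $\Theta$ be its Sen operator, and for $I=[i,j)$ put
\[
 P_I=\prod_{l\in I}\det(\Theta+l)\in S .
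\]
Let $\mu:G\to\OO_L^\times$ be a character that is unramified over $\Q_p(\mu_{p^2})$. Then $(\mu\otimes\breve K)^G$ has a generator $\omega_\mu$, a Gauss sum times an unramified period, with $\|\omega_\mu^{\pm1}\|\ll1$.

\begin{lemma}\label{lem:sen}
The following hold uniformly for small $V$.
\begin{enumerate}
\item For every cocycle $z$ with values in $V\hot B_I$, we have $P_Iz=\partial b$ with $\|b\|\lm\|z\|$.
\item For $b\in V\hot B_I$, we have $\|P_Ib\|\lm\|\partial b\|$.
\item Suppose that $V$ has rank two and Sen weights $0$ and $\lambda$. Let $y$ be an $L$-point of $S$ and $s_0\in(V_y\otimes\Cp)^G$. There is $s\in(V\hot\Cp)^G$ with $s(y)=\lambda(y)s_0$ and $\|s\|\ll\|s_0\|$.
\item Every $b\in\mu\otimes\Cp$ is within $O(\|\partial b\|)$ of $L\omega_\mu$. A cocycle $z$ with values in $\Cp$ is cohomologous to $\beta\log\eps$, with $\beta\in\Q_p$ and $|\beta|\ll\|z\|$.
\end{enumerate}
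\end{lemma}

\begin{proof}
Enlarging $K$ in terms of $K$ and $\delta$ only, we may assume that all twists $V(l)$ are trivial modulo $p^2$ on $G_K$. The Tate--Sen method, in the form given in \cite[\S\S3--4]{BCo}, provides a finite Galois extension $K'/\Q_p$ and a free $S\otimes K'$-module $D\subset V\hot\Cp$ with an orthonormal basis. A generator $\gamma$ of the cyclotomic Galois group of $K'$ acts on $D$ by $\exp(\Theta\log\eps(\gamma))$. In degrees at most one, the cochain complex of $G_{K'}$ on $V\hot\Cp$ is equivalent to $\gamma-1:D\to D$, by maps and homotopies of bounded norm. The field $K'$ and the bounds come from almost \'etale descent and the normalized traces of $K(\mu_{p^\infty})$. They are therefore independent of $S$ and $V$.

Now $\gamma-1$ is $\Theta$ times a bounded automorphism with bounded inverse. Restriction and corestriction give (4), and also (1) and (2) for $I=\{l\}$, with a constant independent of $l$. For general $I$, use the lattice $X^i\OO$ and remove the graded pieces $V\hot\Cp(l)$ one at a time. Each step uses the factor $\det(\Theta+l)$ and costs the same constant.

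In (3), the vector $s_0$ lies in the fibre of $D$ at $y$. Lift it to $v\in D$ with $\|v\|\ll\|s_0\|$. Then $(\lambda-\Theta)v$ is fixed by $G_{K'}$, and we take its average over $G/G_{K'}$.
\end{proof}

We shall use the following coordinates on cohomology. Let $V$ be a representation over a complete noetherian local $\OO_L$-algebra $R$, with $H^0(G,\overline V)=H^2(G,\overline V)=0$. Fix cocycles $z_i$ lifting a basis of $H^1(G,\overline V)$. Suppose that $R\to S^\circ$ sends the maximal ideal to elements of norm less than one. Then every cocycle with values in $V\otimes_RS$ has a unique expression
\begin{equation}\label{eq:coord}
 z=\sum_ic_iz_i+\partial v,\qquad\|z\|=\max(\|c_i\|,\|v\|).
\end{equation}
Indeed, this holds on the graded pieces of the norm filtration, which are sums of copies of $\overline V$, and it follows in general by successive approximation. We identify a class with the vector $(c_i)$ and with the cocycle $\sum c_iz_i$.

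Let $V$ be a de Rham representation over $L$. A cocycle $Z$ with values in $V\otimes t^{-j}\BdR^+$ is cohomologous in $V\otimes\BdR$ to $\mathfrak d(Z)\log\eps$, for a unique $\mathfrak d(Z)\in\DdR(V)$. On $H^1(G,V)$, the map $\mathfrak d$ takes values in $\mathrm{Fil}^0$ and is, up to sign, the transpose of the exponential of $V^\vee(1)$; see \cite[Chapter~II, \S\S1.2, 1.4]{Kato}.

\begin{lemma}\label{lem:rankone}
Let $\nu=\eps^i\mu$, with $\mu$ as above and $\bar\nu\ne1,\eps$.
\begin{enumerate}
\item For $b\in\nu\otimes\B_j$, we have $\|b\|\lm\|\partial b\|$.
\item If $i\le0$ and $z\in H^1(G,\nu)$, then $\|z\|\lm\|\mathfrak d(z)\|$. Here $\DdR(\nu)$ has the basis $t^{-i}\omega_\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
A product of $O(h)$ consecutive non-zero integers of size $O(h)$ has valuation $O(h)$. Suppose first that $i\le0$ or $i>j$. By Lemma~\ref{lem:sen}(2), the polar part of $b$ is $\lm\|\partial b\|$. By Lemma~\ref{lem:rings}(2) we are reduced to $b\in\nu$, where (1) follows from $\bar\nu\ne1$.

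If $1\le i\le j$, the same argument reduces us to $j=i$. Put $x=t^ib\in\mu\otimes(\Bcr^+)^{\varphi=p^i}$. Normalize by $\|x\|=1$, and write $\tau=\|\partial x\|$. By Lemma~\ref{lem:sen}(4) and (2), there is $\lambda\in L$ with $|\lambda|\ll1$ such that
\begin{equation}\label{eq:approx}
 \|x-\lambda\omega_\mu\bmod t^J\|\le p^{O(J)}\tau\qquad\text{for every }J\ge1 .
\end{equation}
Taking $J=i+1$ and using Lemma~\ref{lem:rings}(2), we get $\max(|\lambda|,\tau)\gm1$.

Consider the $\varphi$-equivariant ring homomorphism from $\Acr$ to the Witt vectors of $\overline\F_p$. It kills $x$, because $\varphi x=p^ix$ with $i\ge1$. It maps $\mathrm{Fil}^J\Acr$, which is generated by the $\xi^l/l!$ with $l\ge J$, to elements of valuation at least $J/2$. It fixes $\omega_\mu^d$, where $d=p(p-1)$. Applying it to $x^d-\lambda^d\omega_\mu^d$ and using \eqref{eq:approx}, we obtain
\[
 |\lambda|^d\ll p^{-J/2}+p^{O(J)}\tau .
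\]
Taking for $J$ a large multiple of $h$ gives $\tau\gm1$. This proves (1).

For (2), put $\nu^*=\eps\nu^{-1}$. Lift the basis vector of $\DdR(\nu^*)$ to $b\in\nu^*\otimes\B_{1-i}$. Its exponential is the class of $\partial b$. Applying (1) to $b+v$ for all $v\in\nu^*$ shows that this class has norm $\gm1$. The Tate pairing between the integral cohomology groups of $\nu$ and $\nu^*$ is perfect, and (2) follows by transposition.
\end{proof}

\section{Vanishing of Selmer groups}\label{sec:selmer}

\subsection{Applying the halo theorem}\label{subsec:halo}

Fix a character $\chi_0$ of $\Z_p^\times$ of order $p$. On the disc $\mathcal U=\{|w|\le p^{1/2}\}$, put
\[
 \kappa_w(x)=\chi_0(x)\langle x\rangle^w .
\]
For an integer $m$ we have $\kappa_m(x)=x^m\chi_m(x)$, where $\chi_m$ has conductor $p^2$. Consider the eigencurve of tame level $N$ for the definite quaternion algebra whose discriminant is one prime factor of $N$. We restrict it to the weights $\kappa_w^2$. The point $w=m$ corresponds to weight $2m+2$ and nebentypus $\chi_m^2$.

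By Liu--Wan--Xiao \cite[Theorem~1.3]{LWX}, for each integer $h\ge0$, the forms of slope $h(p-1)v_p(T)$ split off over the annulus $0<v_p(T)<1$ of weight space. They form a locally free module whose rank is bounded independently of $h$. In our case $T=\kappa_w^2(\exp p)-1$ has valuation $1/(p-1)$ for $|w|\le p^{3/4}$. So on that disc the forms of slope $h$ form a locally free module of rank at most $d_0$, say.

Fix a finite extension $L$ of $\Q_p(\mu_{p^2},p^{1/4})$ that contains all extensions of that field of degree at most $d_0$, and whose residue field has more than $d_0$ elements. Let $R$ be the universal deformation ring over $\OO_L$ of the pair $(\bar\rho,\bar u)$. Here $\bar\rho$ is deformed as a representation of $G_{\Q,Np}$ of determinant $\eps$, and $\bar u$ as a character of $G$.

The functor $M\mapsto H^1(G_{E,Np},W\otimes_RM)$ is represented by a finitely generated $R$-module. This holds because $H^0(E,\overline W)=0$ and all cocycles factor through one topologically finitely generated group. A presentation of this module gives fixed matrices $\mathbf D$ and $\mathbf L_v$, $v\mid p$, over $R$. At every $L$-point $y$, we have
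\[
 H^1(G_{E,Np},W_y)=\ker\mathbf D(y),
\]
and $\mathbf L_v(y)$ is localization at $v$ in the coordinates \eqref{eq:coord}.

\begin{lemma}\label{lem:family}
For all $m_0$ in a suitable infinite arithmetic progression, the following holds with $h=2m_0+1$. There are a smooth connected curve $Y=\operatorname{Sp}S$, finite flat of degree at most $d_0$ over $\mathcal U$, and a deformation $(\rho,\psi)$ of $(\bar\rho,\bar u)$ over $S^\circ$, such that:
\begin{enumerate}
\item $\rho|_G$ and $\psi$ are small, uniformly in $h$. The Sen weights of $\rho$ are $w+1$ and $-w$, and that of $\psi$ is $w+1-h$.
\item Each point $y$ over an integer $m\ge h$ has $\rho_y=\rho_f$, for some $f\in H_{2m+2}(Np^4)$ such that $f\otimes\chi_m$ has level $Np^2$ and slope $h$. Moreover, $(\rho_y\psi_y^{-1}\otimes\B_h)^G\ne0$.
\item There is a point $y_0$ over $m_0$ at which $\rho|_G$ has the quotient $\psi_2=\psi_{y_0}=\eps^{-m_0}\mu$, with $\mu$ as in Section~\ref{subsec:rings}. For all vectors $x$,
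\begin{equation}\label{eq:global}
 \|x\|\ll\max_{v\mid p}\bigl(\|\mathbf D(y_0)x\|,\ \|(\mathbf L_v(y_0)x)^-\|\bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take an irreducible Hida family through $g$, twisted to have determinant $\eps$. By Lemma~\ref{lem:seed}(3), the map $x\mapsto(\mathbf Dx,(\mathbf L_vx)^-)$ is injective at $g$, and hence at all but finitely many points of the family. Choose such a point of weight $x^{2m_*}\chi_0^{-2}$, with $p-1\mid m_*$. By continuity, \eqref{eq:global} holds with one constant at a point of weight $x^{2m_0}\chi_0^{-2}$, for all positive $m_0\equiv m_*$ modulo $(p-1)p^e$, if $e$ is large.

This point is an ordinary form $f_0\otimes\chi_0^{-1}$, where $f_0$ has trivial character. Its twin $f_0\otimes\chi_0$ has weight $\kappa_{m_0}^2$ and slope $h$. Let $Y$ be the normalization of an irreducible component through the twin, and let $y_0$ be a point above it. Write the $U_p$-eigenvalue on $Y$ as $p^hu$.

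The residual representation is constant on $Y$. So is the reduction of $u$, because $|u|=1$ over the larger disc $|w|\le p^{3/4}$. Let $\psi$ be the product of $\eps^{1-h}$, of $\kappa_w\circ\eps$, and of the unramified character determined by $u$. We normalize the last factor so that a crystalline period with Frobenius eigenvalue $p^hu$, divided by $t^h$, is an invariant of $\rho\psi^{-1}\otimes\B_h$. Such a period exists at every classical point, by local--global compatibility \cite{Saito}. At $y_0$ this forces $\psi$ to be one of the two characters of $\rho|_G$, and the weights show that it is $\psi_2$.

An element of $S$ of norm less than one has norm at most $|\varpi_L|^{1/d_0}$, as one sees from its characteristic polynomial over $\mathcal U$. This gives (1).

Points over $m\ge h$ have slope less than $2m+1$, so they are classical. For $\ell\mid N$, monodromy at $\ell$ is non-zero at $y_0$. Hence $(\operatorname{tr}\rho(\mathrm{Frob}_\ell))^2=(\ell+1)^2$ on $Y$, and all classical points are new at $\ell$. This gives (2).
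\end{proof}

We fix such an $h$ for the rest of the section.

\subsection{The period and the local classes}

\begin{lemma}\label{lem:period}
There is $e\in(\rho\psi^{-1}\hot\B_h)^G$ with
\[
 \|e\|\lm1,\qquad\|e(y_0)\bmod\BdR^+\|\gm1 .
\]
\end{lemma}

\begin{proof}
Put $V=\rho\psi^{-1}$. The Sen weights of $V(-h)$ are $0$ and $-2w-1$. By Lemma~\ref{lem:sen}(3), there is an invariant $s$ of $V\hot\Cp(-h)$ with $\|s\|\ll1$ and $\|s(y_0)\|\gg|h|_p$. Lift $s$ to $V\hot B_{[-h,0)}$ and apply Lemma~\ref{lem:sen}(1) to its coboundary. We obtain an invariant $\bar e$ of norm $\lm1$ with leading term
\[
 s\prod_{l=1}^{h-1}l\,(l-2w-1).
\]
At $y_0$ the product is $\pm(h-1)!^2$, so $\|\bar e(y_0)\|\gm1$.

By Lemma~\ref{lem:rings}(2), $\bar e$ lifts to $\tilde e\in V\hot\B_h$ of norm $\lm1$. Then $\partial\tilde e$ is a cocycle with values in $V$. By Lemma~\ref{lem:seed}(2), $H^0(G,\overline V)=H^2(G,\overline V)=0$, so \eqref{eq:coord} applies to it.

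At a point $y$ over $m\ge h$, the invariants of $V_y\otimes B_{[-h,0)}$ form a line, by the Sen weights. Since $V_y^G=0$, this line is spanned by the image of the period in Lemma~\ref{lem:family}(2). So $\partial\tilde e(y)$ is a coboundary in $V_y$. These points are Zariski dense, hence $\partial\tilde e=\partial v$ with $v\in V$ and $\|v\|\lm1$. Take $e=\tilde e-v$.
\end{proof}

Put $V'=\sym^{a-1}\rho\otimes\psi^a\eps^{1-a}$. Residually it has the same graded pieces as $W^-$, so $H^1(G,V')=S^a$ by \eqref{eq:coord}. Multiplication by $e^a$ in the symmetric algebra is a $G$-equivariant map $V'\to W\hot\B_{ah}$. Define
\begin{equation}\label{eq:P}
 P(w)=\prod_{i=0}^{r}\ \prod_{l=1}^{ah}\bigl((r-2i)w+a-i-l\bigr).
\end{equation}

\begin{lemma}\label{lem:classes}
There is an $S$-linear map $\Xi:H^1(G,V')\to H^1(G,W)$ of norm $\lm1$ such that, for every $z$,
\begin{equation}\label{eq:Xi}
 \Xi z-P\,e^az\in\partial(W\hot\B_{ah}).
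\end{equation}
At each point $y$ over an integer $m>ah$, the image of $\Xi(y)$ lies in $H^1_f(G,W_y)$.
\end{lemma}

\begin{proof}
Let $z$ be a basis cocycle. The polynomial $P$ is the product $P_I$ for $W$ and $I=[-ah,0)$. By Lemma~\ref{lem:sen}(1), the polar part of $Pe^az$ is the coboundary of an element of norm $\lm1$. Lift this element by Lemma~\ref{lem:rings}(2) and subtract its coboundary. What remains is a cocycle with values in $W$, of norm $\lm1$, and we let $\Xi z$ be its class.

If $m>ah$, then $V'_y$ is de Rham with all weights at least $m+1-ah\ge2$. By the dimension formulas of \cite{BK}, all of $H^1(G,V'_y)$ dies in $H^1(G,V'_y\otimes B_e)$. The last assertion now follows from \eqref{eq:Xi} and \eqref{eq:Hf}.
\end{proof}

\subsection{The estimate at the twin point}

For an $L$-point $y$ of $Y$, vectors $c\in L^n$ and $z\in L^a$, and $b\in L^n\otimes\B_{ah}$, consider the cocycle
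\[
 \Delta_y(c,z,b)=c-e(y)^az-\partial b
\]
with values in $W_y\otimes\B_{ah}$. Here $c$ and $z$ are regarded as cocycles by \eqref{eq:coord}. In this subsection and the next, $c^-$ is always formed at $y_0$.

\begin{proposition}\label{prop:twin}
With $\Delta=\Delta_{y_0}(c,z,b)$, we have
\[
 \max(\|z\|,\|c^-\|)\lm\|\Delta\|,\qquad\|b\|\lm\max(\|c\|,\|\Delta\|).
\]
\end{proposition}

\begin{proof}
Everything is specialized at $y_0$. Choose an integral basis $\mathbf x_1,\mathbf x_2$ of $\rho$ with $\mathbf x_1$ spanning $\psi_1=\eps^{m_0+1}\mu^{-1}$. Since $\psi=\psi_2$, we can write
\[
 e=\lambda\mathbf x_2+\eta\mathbf x_1,\qquad\lambda\in L,\quad\eta\in\psi_1\psi_2^{-1}\otimes\B_h .
\]
The invariance of $e$ gives $\|\partial\eta\|\lm|\lambda|$. By Lemmas~\ref{lem:rankone}(1) and~\ref{lem:period},
\[
 1\lm\|\eta\bmod\BdR^+\|\lm\|\eta\|\lm|\lambda|\lm1 .
\]
The polar part of $\eta$ is invariant. It therefore equals $\beta t^{-h}\omega_\mu^{-2}$, where $\beta\in L$ and $|\beta|^{\pm1}\lm1$.

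Define three elements of $\DdR(\rho)$ by
\[
 d_1=t^{-m_0-1}\omega_\mu^{-1}\mathbf x_1,\qquad
 d_2=t^{m_0}\omega_\mu e,\qquad
 d_3=d_2-\beta d_1 .
\]
Then $d_3\in\rho\otimes t^{m_0}\BdR^+$, so $d_3$ spans the Hodge line. Any two of these elements form a basis, and all the transition matrices have norm $\lm1$. We norm $\DdR(W)$ and $\DdR(V')$ by the monomials in any one of these bases.

The matrix expressing $(d_1,d_2)$ in terms of $(\mathbf x_1,\mathbf x_2)$ is triangular. Both it and its inverse have poles of order $O(h)$ and norm $\lm1$ modulo $t^{O(h)}$. Write $\Delta$ in a basis of $\DdR(W)$. Removing the polar parts by Lemma~\ref{lem:sen}(1), and then applying Lemma~\ref{lem:sen}(4), we obtain
\[
 \|\mathfrak d(c)-\mathfrak d(e^az)\|=\|\mathfrak d(\Delta)\|\lm\|\Delta\| .
\]
Put $\mathcal P=t^{a-1}\sym^{a-1}\DdR(\rho)$. Then
\[
 \mathfrak d(c)\in\mathrm{Fil}^0\DdR(W)=d_3^a\,\mathcal P,\qquad
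 \mathfrak d(e^az)=e^a\mathfrak d(z)\in d_2^a\,\mathcal P .
\]
Since $r=2a-1$, these two subspaces are spanned by complementary sets of monomials in $d_2,d_3$. Moreover, multiplication by $e^a$ carries the monomial basis of $\DdR(V')$ to that of $d_2^a\mathcal P$. Hence
\[
 \|\mathfrak d(c^-)\|\lm\|\mathfrak d(c)\|\lm\|\Delta\|,\qquad\|\mathfrak d(z)\|\lm\|\Delta\| .
\]

Both $W^-$ and $V'$ are successive extensions of characters to which Lemma~\ref{lem:rankone}(2) applies. Their filtrations induce filtrations of integral $H^1$ with free graded pieces of rank one. In adapted bases, $\mathfrak d$ is a triangular $a\times a$ matrix with entries $\lm1$ and diagonal entries $\gm1$. Its inverse therefore has norm $\lm1$, which proves the first inequality.

Applying Lemma~\ref{lem:rankone}(1) to the $n$ graded pieces of $W$ in turn gives $\|b\|\lm\|\partial b\|$. The second inequality follows.
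\end{proof}

\subsection{Applying Jensen's formula}

\begin{proposition}\label{prop:selmer}
For all but $O(h)$ positive integers $m$, there is $f\in H_{2m+2}(Np^4)$ with residual representation $\bar\rho$ such that $f\otimes\chi_m$ has level $Np^2$ and slope $h$, and $H^1_f(E,W_f)=0$.
\end{proposition}

\begin{proof}
Consider the matrix over $S$, of fixed size and of norm $\lm1$, given by
\[
 \mathbf M\bigl(x,(z_v)_{v\mid p}\bigr)=\bigl(\mathbf Dx,\ (\mathbf L_vx-\Xi z_v)_{v\mid p}\bigr).
\]
Suppose that $\mathbf M(y)$ is injective at a point $y$ over an integer $m>ah$. Then $\Xi(y)$ is injective, so by Lemma~\ref{lem:classes} its image is all of $H^1_f(G,W_y)$. It follows that $H^1_f(E,W_y)=0$.

Since $P(m_0)=0$, we bound a minor of $\mathbf M$ from below at a point close to $y_0$. Put $w_1=m_0+p^J$ and $\tau=p^{-J/d_0}$, where $J=C_1h$ and $C_1$ is a large fixed integer. At most $n$ factors of \eqref{eq:P} vanish at $m_0$, and the other factors have total valuation $O(h)$. Hence $|P(w_1)|\gm1$.

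There is a point $y_1$ over $w_1$ such that
\begin{equation}\label{eq:holder}
 |F(y_1)-F(y_0)|\le\tau\qquad\text{for all }F\in S^\circ .
\end{equation}
Indeed, if $F\in S^\circ$ vanishes at $y_0$, then its norm to $\mathcal U$ has absolute value at most $p^{-J}$ at $w_1$. So $|F|\le\tau$ at some point over $w_1$. The $\OO_L$-module of such $F$ is thus a union of at most $d_0$ submodules, one for each point. The residue field has more than $d_0$ elements, so one of these submodules is the whole module.

Suppose that $\Delta_{y_1}(c,z,b)=0$. By \eqref{eq:holder},
\[
 \|\Delta_{y_0}(c,z,b)\|\le p^{C_0h}\tau\max(\|c\|,\|z\|,\|b\|),
\]
with $C_0$ independent of $C_1$. If $C_1$ is large, Proposition~\ref{prop:twin} shows first that the maximum is at most $p^{C_0'h}\|c\|$, with $C_0'$ also independent of $C_1$, and then that
\begin{equation}\label{eq:near}
 \max(\|z\|,\|c^-\|)\le\tau^{1/2}\|c\| .
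\end{equation}

Now let $\delta=\|\mathbf M(y_1)(x,(z_v))\|$ and $c_v=\Xi(y_1)z_v$, so that $\|c_v\|\le\max(\delta,\|x\|)$. By \eqref{eq:Xi}, the bound \eqref{eq:near} applies to the pair $(c_v,P(w_1)z_v)$. Together with \eqref{eq:global} and \eqref{eq:holder}, it gives
\[
 \|x\|\ll\max(\delta,\tau^{1/2}\|x\|).
\]
Hence $\|x\|\ll\delta$, and then $\|z_v\|\le|P(w_1)|^{-1}\|c_v\|\lm\delta$. So all elementary divisors of $\mathbf M(y_1)$ are $\gm1$. Consequently some maximal minor $F_h\in S$ satisfies
\[
 \|F_h\|\lm1,\qquad|F_h(y_1)|\gm1 .
\]

The characteristic polynomial of $F_h$ over $\mathcal U$ then has a non-leading coefficient $\Phi$ with $\|\Phi\|\lm1$ and $|\Phi(w_1)|\gm1$. Since $\mathcal U$ has radius $p^{1/2}$, the number of zeros of $\Phi$ in $|w|\le1$ is at most
\[
 2\log_p\bigl(\|\Phi\|/|\Phi(w_1)|\bigr)\ll h .
\]
If $m>ah$ and $\Phi(m)\ne0$, then $F_h$ is non-zero at some point over $m$. Lemma~\ref{lem:family}(2) completes the proof.
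\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to pass from Selmer groups to central values.

\begin{proposition}\label{prop:converse}
Let $f\in H_{2m+2}(Np^4)$ be principal series at $p$, with residual representation $\bar\rho$, and let $m$ be large in terms of $r$. If
\[
 L(\tfrac12,\sym^rf)\,L(\tfrac12,\sym^rf\otimes\chi_E)=0,
\]
then $H^1_f(E,W_f)\ne0$.
\end{proposition}

Write $W=W_f|_{G_E}$, which is irreducible by Lemma~\ref{lem:seed}(1). Let $\Pi$ be the base change to $E$ of $\sym^rf$. It is tempered, conjugate-symplectic, and Steinberg up to twist above $N$; in particular it is cuspidal. Our hypothesis says that $L(1/2,\Pi)=0$.

\subsection{A cuspidal theta lift}

\begin{lemma}\label{lem:theta}
There is a holomorphic cuspidal representation $\sigma$ of a unitary group $\mathbf U$ for $E/\Q$, of signature $(a+1,a+1)$ or $(a+2,a)$, with the following components.
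\begin{enumerate}
\item At a split prime, $\sigma_\ell=\Pi_\ell\times\mathbf 1_{\GL_2}$.
\item At a non-split prime, $\sigma_\ell$ is the Langlands quotient of $|\cdot|_E^{1/2}\rtimes\pi'_\ell$, where $\pi'_\ell$ is tempered with base change $\Pi_\ell$.
\item The lowest $K$-type of $\sigma_\infty$ has highest weight
\[
 (rm,\dots,3m,m,0,0,-m,-3m,\dots,-rm)+O(n).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a definite Hermitian space of dimension $n$ that is split at all finite places, except possibly at one inert prime dividing $N$. By \cite{KMSW,CZ}, its unitary group has an automorphic representation $\pi$ with base change $\Pi$ at every place. The highest weight of $\pi_\infty$ is $(rm,(r-2)m,\dots,-rm)$. We use theta lifts with trivial splitting characters.

At each finite place, there is exactly one $n$-dimensional skew-Hermitian space to which $\pi_\ell$ lifts. The lift $\pi'_\ell$ is tempered, with the same parameter \cite[\S4]{GI}. By the product formula, these local spaces come from a global space $Z$ of signature $(a,a)$ or $(a+1,a-1)$. Let $\mathbf U$ be the unitary group of the sum of $Z$ and a hyperbolic plane.

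Since $\pi$ is tempered at the unramified places, it does not lift to any smaller space in the Witt tower of $Z$. Since $L(1/2,\Pi)=0$, the Rallis inner product formula \cite{Yamana} shows that its lift to $Z$ also vanishes. By the tower property, its lift $\sigma$ to $\mathbf U$ is cuspidal.

All local lifts to $\mathbf U$ are non-zero. At finite places they are given by (1) and (2), by \cite{Minguez} and \cite[Theorem~4.3]{AG}. At infinity, the lift is the lowest weight module in (3), by \cite{KV}. The Rallis inner product formula for $\mathbf U$ involves $L(3/2,\Pi)$, which is non-zero. The local zeta integrals are non-zero because the local lifts are. At finite places this is proved in \cite[\S11]{GQT}, and at infinity it follows from compactness. Hence $\sigma\ne0$, by \cite{GQT}.
\end{proof}

We normalize the Galois representations $V$ attached to $\mathbf U$ by $V^c\simeq V^\vee(1)$. The one attached to $\sigma$ is
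\[
 V_\sigma=W\oplus\mathbf 1\oplus\eps .
\]

\subsection{Controlling the monodromy}

Let $\nu_\ell$ be the rank of the monodromy operator of $W$ at a place above $\ell\ne p$. Thus $\nu_\ell=n-1$ if $\ell\mid N$, and $\nu_\ell=0$ otherwise.

\begin{lemma}\label{lem:mono}
Let $\ell\ne p$, and let $K_\ell$ be a compact open subgroup with $\sigma_\ell^{K_\ell}\ne0$. There is an element $z_\ell$ of the Hecke algebra of level $K_\ell$ that acts non-trivially on $\sigma_\ell$, and kills every tempered representation whose parameter has monodromy of rank greater than $\nu_\ell$.
\end{lemma}

\begin{proof}
The tempered representations in question with $K_\ell$-fixed vectors lie in finitely many families, each obtained by inducing all complex unramified twists of a discrete series. The rank of the monodromy is constant in each family. If the annihilator of these families killed $\sigma_\ell$, then $\sigma_\ell$ would be a subquotient of one of their members $I$, since the Hecke algebra is finite over its center. We show that this is impossible.

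The parameter of $I$ has the same semisimplification as that of $\sigma_\ell$; see \cite{Moeglin}. Suppose that $\ell$ is non-split. Then $\sigma_\ell$ embeds in $|\cdot|^{-1/2}\rtimes\pi'_\ell$, so a Jacquet module of $I$ has an exponent beginning with $|\cdot|^{-1/2}$. By Casselman's criterion, this entry cannot come from the discrete series of the smaller unitary group. By the geometric lemma, one of the segments defining $I$, or its dual, therefore has largest entry $|\cdot|^{-1/2}$. So the parameter of $I$ has a Jordan block with largest entry $|\cdot|^{-1/2}$ and another with smallest entry $|\cdot|^{1/2}$. The same holds if $\ell$ is split, because $\sigma_\ell$ then has an exponent beginning with $|\cdot|^{-1/2}$ and ending with $|\cdot|^{1/2}$.

If $\ell\nmid N$, the other $n$ entries are unitary, so all blocks have size one. If $\ell\mid N$, the two blocks have size at most $a$ each, so there are at least three blocks. In either case the monodromy has rank at most $\nu_\ell$, a contradiction.
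\end{proof}

\subsection{Deforming the theta lift}

Identify $\mathbf U(\Q_p)$ with $\GL_{n+2}(\Q_p)$ by a place $\mathfrak p\mid p$. A character in the Jacquet module of $\sigma_p$ orders the smooth characters $\eta_1,\dots,\eta_{n+2}$ attached to $V_\sigma$ at $\mathfrak p$. By the geometric lemma, the only constraint is the one imposed by $\mathbf 1_{\GL_2}$. It says that the characters of $\mathbf 1$ and $\eps$ occur in the non-ordinary order, with $\mathbf 1$ before $\eps$. We place the character of $\mathbf 1$ \emph{first} and that of $\eps$ \emph{last}. At $\bar{\mathfrak p}$ the ordering is reversed and dualized, so the character of $\mathbf 1$ is again first.

We use the cuspidal eigenvariety of Andreatta--Iovita--Pilloni \cite{AIP} and Brasca \cite{Brasca}; for arbitrary nebentypus at $p$, see Boxer--Pilloni \cite[\S6]{BP}. These references treat the similitude group. We extend $\sigma$ to that group, use only the Hecke operators of $\mathbf U$, and restrict the resulting forms to $\mathbf U$.

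Fix a neat tame level $\prod K_\ell$ at which $\sigma$ occurs. There are a connected smooth affinoid neighbourhood $\mathcal W$ of the weight of our eigenform, in the full weight space, and a finite projective $\OO(\mathcal W)$-module $M$ of overconvergent cusp forms of bounded slope. The module $M$ carries commuting actions of the Hecke algebra away from $p$ and of the $U_p$-operators. Our eigenform lies in a fibre of $M$; no regularity of its weight is needed for this. The fibres at sufficiently regular locally algebraic weights consist of classical holomorphic cusp forms.

Let $z$ be the product of the $z_\ell$ over the finitely many $\ell\ne p$ at which $K_\ell$ is not hyperspecial. The submodule $zM$ is torsion-free over $\mathcal W$, so each component of its support in the eigenvariety maps onto $\mathcal W$. The support contains the point $x_0$ of our eigenform, because $z$ does not kill $\sigma$. Outside a proper closed subset of $\mathcal W$, the module $zM$ is a direct summand of $M$.

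Choose a line through the weight of $x_0$, in a strictly dominant integral direction, that is not contained in this closed subset. Pulling back the support and normalizing, we obtain a smooth connected affinoid curve $\mathcal C$ through $x_0$. It has infinitely many classical points $x$ of very regular weight, whose automorphic representations are not killed by $z$.

By regularity, these representations have generic Arthur parameters. By \cite{Mok,KMSW,CZ} and \cite{Caraiani}, they are tempered, and they have Galois representations $V_x$ satisfying local--global compatibility. By Lemma~\ref{lem:mono}, the monodromy of $V_x$ above each $\ell\ne p$ has rank at most $\nu_\ell$.

The traces of the $V_x$ interpolate to a pseudo-character on $\mathcal C$. Pass to a finite cover and shrink around $x_0$. The pseudo-character is then the trace of a direct sum $\bigoplus\mathcal V_i$ of free $\OO(\mathcal C)$-representations, each generically absolutely irreducible. For almost all classical $x$, the fibre of this sum is $V_x$. So its monodromy has rank at most $\nu_\ell$, generically and hence in the reduction of any stable lattice at $x_0$.

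At $\mathfrak p$, the Sen weights are affine-linear functions $k_1,\dots,k_{n+2}$ on our line, with pairwise non-constant differences. They are decreasing at the classical points. By Lemma~\ref{lem:theta}(3),
\begin{equation}\label{eq:k1}
 k_1(x_0)=rm+O(n)\ne0 .
\end{equation}
The character $\delta_1$ of $\Q_p^\times$, given at classical points by $\delta_1(u)=\eta_1(u)u^{k_1}$, is analytic on $\mathcal C$. At these points, $H^0(D_{\mathrm{rig}}(V_x)\otimes\delta_1^{-1})\ne0$. This is a Zariski closed condition, by \cite[Theorem~4.4.5]{KPX}. Hence one constituent $\mathcal V=\mathcal V_i$ satisfies it at every point of $\mathcal C$, for every choice of lattice. Since $\eta_1(x_0)=1$, we conclude that
\begin{equation}\label{eq:cris}
 \Dcr(\mathcal V_{x_0}|_{G_{\mathfrak p}})^{\varphi=1}\ne0 .
\end{equation}

\subsection{The lattice argument}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
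By purity, neither $W$ nor $\eps$ has a crystalline period with $\varphi=1$. So \eqref{eq:cris} shows that $\mathcal V$ is the unique constituent whose reduction contains $\mathbf 1$. The same argument at $\bar{\mathfrak p}$ therefore gives \eqref{eq:cris} there, for the same $\mathcal V$.

Suppose that $\mathcal V$ has rank one. Then $k_1$ minus its Sen weight is a non-negative integer at every point, and is therefore constant. The Sen weight is one of the $k_i$, so it equals $k_1$. But it vanishes at $x_0$, contradicting \eqref{eq:k1}.

Thus $\mathcal V$ is generically irreducible of rank at least two, and $\mathbf 1$ occurs once in its reduction. By Ribet's lemma, in the form used in \cite{BC04}, we may choose the lattice so that $\mathbf 1$ is the only irreducible quotient of $\mathcal V_{x_0}$. Then $\mathcal V_{x_0}$ has a non-split quotient
\[
 0\to W'\to\mathcal X\to\mathbf 1\to0,\qquad W'=W\ \text{ or }\ W'=\eps .
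\]
At each place above $p$, the period in \eqref{eq:cris} maps non-trivially to $\Dcr(\mathbf 1)$. So the class of $\mathcal X$ lies in $H^1_f$ at both of these places.

Suppose that $W'=\eps$. If $\mathcal X$ were ramified above some $\ell\ne p$, then the monodromy of $\bigoplus\mathcal V_{i,x_0}$ would have rank at least $\nu_\ell+1$, because $W$ occurs as a further subquotient. Hence $\mathcal X$ defines a non-zero element of
\[
 H^1_f(E,\overline\Q_p(1))=\OO_E^\times\otimes\overline\Q_p=0,
\]
which is absurd. Therefore $W'=W$. Since $H^1(E_v,W)=0$ for $v\nmid p$, the class of $\mathcal X$ is a non-zero element of $H^1_f(E,W)$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $q=Np^4$. We may assume that $X$ is an integer. Consider the first $2X+1$ slopes $h$ supplied by Lemma~\ref{lem:family}; they satisfy $h\ll X$. Call $m$ \emph{good} for $h$ if some form $f$ counted by $\mathcal N(2m+2)$ is such that $f\otimes\chi_m$ has slope $h$. By Propositions~\ref{prop:selmer} and~\ref{prop:converse}, each $h$ has only $O(X)$ bad values of $m$. So there are $O(X^2)$ bad pairs $(h,m)$.

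For fixed $m$, different slopes give different forms. If $\mathcal N(2m+2)\le X$, then $m$ is therefore bad for more than $X$ slopes. This happens for $O(X)$ values of $m$, which proves \eqref{eq:main}.
\end{proof}

\section{Applications of Theorem~\ref{thm:main}}\label{sec:app}

\begin{proof}[Proof of Corollaries~\ref{cor:prop} and~\ref{cor:weights}]
Taking $X=1$ in \eqref{eq:main} shows that $\mathcal N(k)>0$ for all but finitely many even $k$. Next take $X=cK$, with $c$ small in terms of $\delta$. Then $\mathcal N(k)>cK\ge ck$ for all but $\delta K$ of the even $k\le K$. This proves Corollary~\ref{cor:weights}. With $\delta=1/4$ we obtain $\sum_{k\le K}\mathcal N(k)\gg K^2$, while $\sum_{k\le K}\#H_k(q)\ll_qK^2$. This proves Corollary~\ref{cor:prop}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:periods}]
The exterior square of $\sym^rf$ is the sum of the trivial representation and the cuspidal representations $\sym^{4j}f$, $1\le j<a$. Its $L$-function therefore has a pole at $s=1$. By Friedberg--Jacquet \cite{FJ}, the linear period is then non-zero exactly when $L(1/2,\sym^rf)\ne0$. Now apply Corollary~\ref{cor:prop}.
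\end{proof}

\end{document}
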